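\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Haus}{\mathcal H}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Isotropic positive definite functions and the sphere]{Isotropic positive definite functions on Riemannian manifolds\\ and a characterization of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

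\begin{abstract}
We prove that round spheres are the only closed Riemannian manifolds whose distance is of negative type, and hence the only ones that carry L\'evy's Brownian field. More generally, on a complete manifold every isotropic positive definite function that is H\"older continuous of order greater than $1/2$ at zero is constant beyond the injectivity radius, and it can have nonzero slope at a cut distance only on a round sphere. In dimension at least three, with no condition at zero, nonzero slope at all cut distances forces a closed manifold to be homeomorphic to a sphere. The real projective plane shows that both characterizations are sharp: its fractional index is exactly $1/2$. The first step of the proof extends the differentiability theorem of Tr\"ubner and Ziegel from spheres to all complete manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The standard covariance models on Euclidean spaces and spheres are functions of the distance between two points; see \cite{Gneiting2013}. On these spaces harmonic analysis decides which functions are admissible. On a general Riemannian manifold there is no Schoenberg expansion, and it is not clear which of the models survive.

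Throughout, $M$ is a smooth, connected, complete Riemannian manifold of dimension $d\ge2$, without boundary. It is called closed if it is compact. Let $\vartheta$ be its distance, $D\le\infty$ its diameter, $\iota$ its injectivity radius, and $I:=[0,D]\cap\R$. A continuous function $\gamma:I\to\R$ belongs to $\Gamma(M)$ if $\gamma(0)=0$ and
\begin{equation*}
 \sum_{i,j=1}^N c_ic_j\,\gamma\bigl(\vartheta(x_i,x_j)\bigr)\le0
\end{equation*}
for all $x_1,\ldots,x_N\in M$ and all real $c_1,\ldots,c_N$ with sum zero. These are the isotropic variograms. If $\psi$ is continuous and $\psi(\vartheta(x,y))$ is positive definite, then $\psi(0)-\psi\in\Gamma(M)$, so all our results apply to isotropic positive definite functions. A \emph{cut distance} is the distance from a point of $M$ to one of its cut points. If $M$ is closed, the cut distances fill $[\iota,D]$. Derivatives are finite, and at $D$ they are taken from the left.

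Positive definiteness forces smoothness away from the origin. This was shown for $\R^d$ by Schoenberg \cite{Schoenberg1938} and Gneiting \cite{Gneiting1999}, and for $\Sph^d$ by Ziegel \cite{Ziegel2014} and Tr\"ubner and Ziegel \cite{TZ2017}. The order found for spheres is optimal, the even-dimensional case being due to Ge \cite{Ge2026}. Our first result is that no symmetry is needed.

\begin{theorem}\label{thm:smooth}
Let $\gamma\in\Gamma(M)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $k\ge0$ and $t\mapsto\gamma(|t|)$ is $2k$ times differentiable at $0$, then $\gamma\in C^{2k+\lfloor(d-1)/2\rfloor}(0,D)$.
\item If $\alpha>0$ and $\gamma(t)=O(t^\alpha)$ as $t\to0$, then $\gamma\in C^r(0,D)$ for every integer $0\le r<\alpha+(d-1)/2$.
\end{enumerate}
\end{theorem}

The distance is singular on the cut locus, and this conflicts with the smoothing just described. We use the conflict to settle an existence problem. L\'evy's Brownian field on $M$ is the centered Gaussian field whose increments have variance $\vartheta(x,y)$. It exists exactly when $t\mapsto t$ belongs to $\Gamma(M)$, that is, when $M$ is of \emph{negative type}. Likewise, a fractional Brownian field with Hurst parameter $\alpha/2$ exists exactly when $t^\alpha\in\Gamma(M)$.

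L\'evy \cite{Levy1959} constructed the field on round spheres, and the question of which other manifolds carry it has been studied since. Morozova and Chentsov \cite{MC1968} treated simply connected surfaces of nonpositive curvature and found an obstruction from closed geodesics, which Venet \cite{Venet2016} developed further. Hjorth, Kokkendorff and Markvorsen \cite{HKM2002} showed that closed manifolds of negative type are simply connected. The admissible powers are known for spheres and real hyperbolic spaces \cite{Istas2005} and for cylinders \cite{Venet2019}. For other homogeneous spaces, including projective spaces, see \cite{FH1974,BMN2024}. Feragen and Hauberg \cite{FH2016} raised the related question of positive definiteness of exponential kernels at a fixed scale. As far as we know, the closed manifolds of negative type have not been classified before in any dimension $d\ge2$.

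\begin{theorem}[Rigidity]\label{thm:rigid}
Suppose that $\iota<\infty$, that $\gamma\in\Gamma(M)$, and that $\gamma(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>1/2$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\gamma$ is constant on $I\cap[\iota,\infty)$;
\item if $\gamma$ has a nonzero derivative at some cut distance, then $M$ is isometric to a round sphere.
\end{enumerate}
In particular, a closed manifold is of negative type if and only if it is a round sphere.
\end{theorem}

From dimension three on, a topological conclusion holds with no condition at zero.

\begin{theorem}[Sphere theorem]\label{thm:top}
Let $d\ge3$, and suppose that some $\gamma\in\Gamma(M)$ has a nonzero derivative at every cut distance. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item the cut point along any geodesic, if it exists, is a conjugate point of multiplicity at least $d-2$;
\item if $M$ is closed, it is homeomorphic to $\Sph^d$.
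\end{enumerate}
\end{theorem}

One example shows that $\alpha>1/2$ in Theorem~\ref{thm:rigid}(ii) and $d\ge3$ in Theorem~\ref{thm:top}(ii) are both needed.

\begin{theorem}\label{thm:rp2}
The function $\sqrt t$ belongs to $\Gamma(\RP^2)$ for the round metric on $\RP^2$.
\end{theorem}

When $\gamma\circ\vartheta$ is smooth, it comes from a helical immersion, and the relation of such immersions to the cut locus is classical \cite{Besse1978,Sakamoto1982}. The difficulty here is that $\gamma$ may be rough and the cut locus of a smooth metric may be very irregular. We show that an increment of the field at $p$ is correlated with a wavelet coefficient at each corner of $\gamma(\vartheta(p,\cdot))$. These coefficients are almost orthogonal, so Bessel's inequality limits the number of corners. Under the hypothesis of Theorem~\ref{thm:rigid}(ii), each cut locus shrinks to a point and the wiedersehen theorem applies.

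Section~2 collects facts about embeddings and cut loci. Section~3 proves Theorem~\ref{thm:smooth}, and Section~4 contains the main estimate. Theorems~\ref{thm:rigid} and~\ref{thm:top} are proved in Section~5 and Theorem~\ref{thm:rp2} in Section~6. Section~7 gives the consequences for Brownian fields and covariance models and states what remains open.

\section{Hilbert space embeddings and cut loci}

The letter $C$ denotes a positive constant that may change from line to line. We write $\Haus^s$ for Hausdorff outer measure.

\subsection{The embedding of a variogram}

Fix $\gamma\in\Gamma(M)$ and put $K(x,y):=\gamma(\vartheta(x,y))$. By Schoenberg's embedding theorem \cite{Schoenberg1938b}, there is a map $X$ from $M$ to a real Hilbert space with $\norm{X(x)-X(y)}^2=2K(x,y)$. It is continuous, and
\begin{equation}\label{eq:polar}
 \ip{X(x)-X(x')}{X(y)-X(y')}=K(x,y')+K(x',y)-K(x,y)-K(x',y').
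\end{equation}
We complexify the Hilbert space, with inner product linear in the first variable.

Put $\omega(h):=\sup\{\gamma(t):t\in I,\ t\le h\}$. Dividing a minimizing geodesic of length $t$ into $\lceil t/h\rceil$ equal parts and using the triangle inequality for $X$ gives
\begin{equation}\label{eq:doubling}
 0\le\gamma(t)\le(1+t/h)^2\omega(h),\qquad t\in I,\ h>0.
\end{equation}

\subsection{The cut locus}

We use the following standard facts \cite{Sakai1996}. A \emph{segment} is a minimizing unit-speed geodesic. For $v$ in the unit sphere $S_pM$, the cut time $c(v)\in(0,\infty]$ is the supremum of the $t$ with $\vartheta(p,\exp_ptv)=t$. The function $c$ is continuous on the connected unit tangent bundle $SM$, with infimum $\iota$ and supremum $D$. Hence every number in $(\iota,D)$ is a cut distance. Put
\[
 e(v):=\exp_p(c(v)v),\qquad \Cut(p):=\{e(v):v\in S_pM,\ c(v)<\infty\}.
\]
An interior point of a segment from $p$ is not in $\Cut(p)$. The distance is smooth near $(p,q)$ if $q\notin\Cut(p)\cup\{p\}$. If $M$ is closed, then $\Cut(p)$ is a compact deformation retract of $M\setminus\{p\}$.

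Fix $p$ and put $u:=\vartheta(p,\cdot)$. For $q\ne p$, let $A(q)\subset S_pM\times S_qM$ be the compact set of pairs $(\dot\sigma(0),-\dot\sigma(u(q)))$, where $\sigma$ runs over the segments from $p$ to $q$. The first entry of a pair determines the second. Define
\[
 m_q(v,w):=\max_{(\xi,\eta)\in A(q)}\bigl(\ip\xi v+\ip\eta w\bigr),\qquad v\in T_pM,\ w\in T_qM.
\]
The \emph{singular set} $\Sigma_p\subset\Cut(p)$ consists of the points joined to $p$ by at least two segments. We recall the proof of two well-known properties.

\begin{lemma}\label{lem:variation}
If $x_h$ and $y_h$ are smooth curves with $x_0=p$, $y_0=q$ and initial velocities $v$ and $w$, then
\begin{equation}\label{eq:variation}
 \vartheta(x_h,y_h)=u(q)-h\,m_q(v,w)+o(h),\qquad h\to0^+.
\end{equation}
Moreover, uniformly for $q$ in a compact subset of $M\setminus\{p\}$, for $(\xi,\eta)\in A(q)$, and for small $w$,
\begin{equation}\label{eq:semiconcave}
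 u(\exp_qw)\le u(q)-\ip\eta w+C|w|^2.
\end{equation}
\end{lemma}

\begin{proof}
If $z$ is the midpoint of the segment with data $(\xi,\eta)$, then $\vartheta$ is smooth near $(p,z)$ and $(z,q)$. So for any $z_h\to z$,
\[
 \vartheta(x_h,z_h)+\vartheta(z_h,y_h)=\vartheta(p,z_h)+\vartheta(z_h,q)-h\bigl(\ip\xi v+\ip\eta w\bigr)+o(h).
\]
Taking $z_h=z$ gives the upper bound in \eqref{eq:variation}. Taking for $z_h$ midpoints of segments from $x_h$ to $y_h$, along convergent subsequences, gives the lower bound.

For \eqref{eq:semiconcave}, fix a small $\rho>0$ and put $z:=\exp_q(\rho\eta)$. Then $u\le u(q)-\rho+\vartheta(z,\cdot)$, and we apply Taylor's formula to $\vartheta(z,\cdot)$ at $q$.
\end{proof}

Our estimate will control $\Sigma_p$, which need not be closed. To pass to $\Cut(p)$ we use a construction of Cannarsa, Cheng and Fathi \cite{CCF2017}.

\begin{lemma}\label{lem:cut}
Let $Q\subset\Cut(p)$ be nonempty and compact, and let $V$ be a neighborhood of $Q$ in $M$.
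\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Haus^1(\Sigma_p\cap V)=0$ and $Q$ is connected, then $Q$ is a point.
\item If $\Haus^2(\Sigma_p\cap V)=0$, then $Q$ has covering dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in Q$ and small $\tau>0$, consider $y\mapsto u(y)-\vartheta(x,y)^2/(2\tau)$. Since $u$ is $1$-Lipschitz, this function attains its maximum, and does so only in the closed ball of radius $2\tau$ about $x$. For small $\tau$ that ball is convex, and by \eqref{eq:semiconcave} the function is strictly concave along geodesics in it. The maximizer $T(x)$ is therefore unique, and so it depends continuously on $x$.

Suppose that $y:=T(x)\notin\Sigma_p$, and write $A(y)=\{(\xi,\eta)\}$. By \eqref{eq:variation}, the first-order condition at the maximum is $\exp_y^{-1}x=\tau\eta$. Then $x$ is an interior point of the segment from $p$ to $y$, contrary to $x\in\Cut(p)$. Thus $T$ maps $Q$ continuously into $\Sigma_p\cap V$ and moves points by at most $2\tau$.

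In case (i), the connected $\Haus^1$-null set $T(Q)$ is a point. Hence $Q$ has diameter at most $4\tau$ for every small $\tau$. In case (ii), the compact $\Haus^2$-null set $T(Q)$ has dimension at most one, by Szpilrajn's theorem \cite[Ch.~VII]{HW1941}. So it has a finite open cover by sets of diameter less than $\tau$, no three of which meet. Their preimages form such a cover of $Q$, with diameters at most $5\tau$.
\end{proof}

Finally, we quote the wiedersehen theorem. It is due to Green \cite{Green1963} for $d=2$, and to Berger, Kazdan, Weinstein and Yang in higher dimensions; see \cite[Appendices D and E]{Besse1978} and \cite{Yang1980}.

\begin{theorem}\label{thm:wieder}
If $M$ is closed, $\iota=D$, and the cut locus of every point is a single point, then $M$ is isometric to a round sphere.
\end{theorem}

\section{Interior differentiability}

We test $K$ against waves whose phase is a distance function. This amounts to integrating the field over parallel hypersurfaces, a local substitute for Matheron's mont\'ee. The stationary phase results we use are in \cite[Sec.~7.7]{Hormander1990}.

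\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
In both cases $\gamma(t)=P(t^2)+\gamma_0(t)$, where $P$ is a polynomial and $\gamma_0(t)=O(t^\alpha)$. In case (i) we have $\alpha=2k$ and put $s:=2k$. In case (ii) we take any $s\in[0,\alpha)$.

For real $r$, let $\mathcal A_r$ be the space of $f\in L^1(\R)$ with $\int|\hat f(\lambda)|(1+|\lambda|)^r\dd\lambda<\infty$. It is stable under multiplication by $C_c^\infty(\R)$, and it lies in $C^{\lfloor r\rfloor}$ when $r\ge0$. It suffices to show that $\gamma$ belongs locally on $(0,D)$ to $\mathcal A_{s+(d-1)/2}$.

Fix $t_0\in(0,D)$ and a segment $\sigma:[-\delta,t_0+\delta]\to M$ with $\delta>0$. Put $p:=\sigma(0)$, $q:=\sigma(t_0)$ and $b:=\vartheta(\sigma(-\delta),\cdot)$. Near $\sigma([0,t_0])$ the function $b$ is smooth, and its gradient lines are unit-speed geodesics. Let $\chi_1,\chi_2\ge0$ be smooth functions with small supports, positive at $p$ and $q$ respectively. For $\lambda\ge0$ define
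\[
 X_j(\lambda):=\int_M\chi_j(x)e^{i\lambda b(x)}X(x)\dd x.
\]
We have $\ip{X(y)}{X(x)}=\frac12\norm{X(x)}^2+\frac12\norm{X(y)}^2-K(x,y)$, and $\int\chi_je^{i\lambda b}$ decreases rapidly in $\lambda$. Hence, up to rapidly decreasing terms,
\begin{equation}\label{eq:Xjl}
 \ip{X_j(\lambda)}{X_l(\lambda)}=-\iint K(x,y)\chi_l(x)\chi_j(y)e^{i\lambda(b(y)-b(x))}\dd y\dd x.
\end{equation}

\smallskip
\noindent\emph{Step 1: The diagonal terms.}
We claim that
\begin{equation}\label{eq:diag}
 \int_0^\infty\norm{X_j(\lambda)}^2\lambda^{d-1+s}\dd\lambda<\infty,\qquad j=1,2.
\end{equation}
For $l=j$, the smooth kernel $P(\vartheta^2)$ contributes a rapidly decreasing term to \eqref{eq:Xjl}. Let $\rho$ be a small number exceeding the diameter of $\supp\chi_j$. In polar coordinates the contribution of $\gamma_0$ is $-\int_0^\rho\gamma_0(t)t^{d-1}J(t,\lambda t)\dd t$, where
\begin{align*}
 J(t,\mu)&:=\int_M\int_{S_xM}\chi_j(x)\chi_j(\exp_xtv)\Theta(x,tv)e^{i\mu\phi(x,v,t)}\dd v\dd x,\\
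 \phi(x,v,t)&:=t^{-1}\bigl(b(\exp_xtv)-b(x)\bigr),
\end{align*}
and $\Theta$ is the Jacobian of $\exp_x$. The phase is smooth up to $t=0$, where it equals $\ip{\nabla b(x)}v$. For small $\rho$ it therefore has exactly two critical points in $v$, both nondegenerate. Since $|\phi|\le1$ and $\phi=\pm1$ at $v=\pm\nabla b(x)$, the critical values are exactly $\pm1$. Stationary phase gives, for $\mu\ge1$,
\begin{equation}\label{eq:J}
 J(t,\mu)=e^{i\mu}a_+(t,\mu)+e^{-i\mu}a_-(t,\mu),\qquad |\partial_t^m\partial_\mu^na_\pm|\le C_{m,n}\mu^{-n}.
\end{equation}

Take $\beta\in C_c^\infty(\R)$ with $\beta\ge0$ and $\beta=1$ on $[-2,2]$. Up to a term bounded in $R$,
\begin{equation}\label{eq:truncated}
 \int_0^\infty\norm{X_j(\lambda)}^2\lambda^{d-1+s}\beta(\lambda/R)\dd\lambda
 =-\int_0^\rho\frac{\gamma_0(t)}{t^{1+s}}F(t,Rt)\dd t,
\end{equation}
where $F(t,T):=\int_0^\infty J(t,\mu)\mu^{d-1+s}\beta(\mu/T)\dd\mu$. For $T\le1$ we have $F=O(T)$. For $T\ge1$, repeated integration by parts using \eqref{eq:J} gives $F(t,T)=F_\infty(t)+O(T^{-1})$, with $F_\infty$ smooth on $[0,\rho]$. Thus $F$ is bounded, and \eqref{eq:truncated} is bounded in $R$ if $s<\alpha$.

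If $s=\alpha=2k$, then $F(0,T)$ is a constant multiple of
\[
 \int_{\R^d}e^{i\xi_1}|\xi|^{2k}\beta(|\xi|/T)\dd\xi.
\]
This is $T^{d+2k}$ times the value of a fixed Schwartz function at $(T,0,\ldots,0)$, so $F_\infty(0)=0$. Hence $|F(t,T)|\le C(t+\min\{T,T^{-1}\})$, and \eqref{eq:truncated} is again bounded. Fatou's lemma gives \eqref{eq:diag}.

\smallskip
\noindent\emph{Step 2: The cross term.}
For $x\in\supp\chi_1$ and $y\in\supp\chi_2$, write $y=\exp_xtv$ with $t=\vartheta(x,y)$. Then $(x,v,t)$ is close to $(p,\dot\sigma(0),t_0)$. The phase $v\mapsto b(\exp_xtv)-b(x)$ attains its maximal value $t$ at $v=\nabla b(x)$.

This maximum is nondegenerate. Indeed, let $0\ne w\perp\dot\sigma(t_0)$. The Hessians of $b$ and of $\vartheta(p,\cdot)$ at $w$ are the index forms of the Jacobi fields that equal $w$ at $q$ and vanish at $\sigma(-\delta)$ and at $p$, respectively. Extend the second field by zero to $[-\delta,0]$. The extension is not a Jacobi field, so by the index lemma its index form is strictly larger than that of the first. This proves nondegeneracy at $(x,t)=(p,t_0)$, and hence nearby.

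If the supports are small, no other critical point occurs. Stationary phase in $v$, followed by integration in $x$, gives for every $N$
\begin{equation}\label{eq:cross}
 \lambda^{(d-1)/2}\ip{X_2(\lambda)}{X_1(\lambda)}=\sum_{n<N}\lambda^{-n}\int a_n(t)\gamma(t)e^{i\lambda t}\dd t+O(\lambda^{-N}),
\end{equation}
with $a_n\in C_c^\infty(0,D)$. Here $a_0$ is a nonzero constant times a nonnegative function that is positive at $t_0$.

\smallskip
\noindent\emph{Step 3: Iteration.}
Let $r\le s+(d-1)/2$, and suppose that $\gamma$ is locally in $\mathcal A_{r-1}$ on $(0,D)$. By \eqref{eq:diag} and the Cauchy--Schwarz inequality, the left side of \eqref{eq:cross} is absolutely integrable on $[1,\infty)$ against $\lambda^r\dd\lambda$. So are the terms with $n\ge1$, and so is the remainder for large $N$. The term with $n=0$ therefore has the same property. Since $\gamma$ is real, conjugation takes care of negative $\lambda$, and $a_0\gamma\in\mathcal A_r$. As $t_0$ was arbitrary, $\gamma$ is locally in $\mathcal A_r$.

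Every continuous function is locally in $\mathcal A_r$ for $r<-1$, so finitely many steps reach $r=s+(d-1)/2$.
\end{proof}

\section{The size of the singular set}

Fix $\gamma\in\Gamma(M)$ and $p\in M$. Let $\Sigma_p^\gamma$ be the set of $q\in\Sigma_p$ for which $\gamma'(u(q))$ exists and is nonzero. The following is our main estimate.

\begin{proposition}\label{prop:size}
The set $\Sigma_p^\gamma$ is a countable union of sets $E$ with the following property: for all small $h>0$, every $h$-separated subset of $E$ has at most $C_E\,\omega(h)^2/h^2$ points. Consequently $\Haus^2(\Sigma_p^\gamma)=0$. If $\gamma(t)=o(\sqrt t)$ as $t\to0$, then $\Haus^1(\Sigma_p^\gamma)=0$.
\end{proposition}

\subsection{Almost orthogonality}

Take normal coordinates on a small ball $U$ centered at a point $q_0$. On $U\times U$,
\begin{equation}\label{eq:dist}
 \vartheta(x,y)^2=G(x,y)(x-y)\cdot(x-y),
\end{equation}
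where $G$ is a smooth matrix function and $G(0,0)$ is the identity. Let $\zeta\in\R^d$ be a unit vector. Let $\varphi$ be a Schwartz function whose Fourier transform is supported in $\{|\xi-\zeta|\le1/10\}$; in particular $\varphi$ annihilates polynomials. For $q\in U$ define
\[
 Y_h(q):=h^{-d}\int_U\varphi\Bigl(\frac{x-q}h\Bigr)\bigl(X(x)-X(q)\bigr)\dd x.
\]
The function $K(\cdot,y)$ can oscillate only in the direction of $y$. This gives the next lemma without any smoothness of $\gamma$.

\begin{lemma}\label{lem:orth}
There is a neighborhood $U'\subset U$ of $q_0$ such that, for every $N$,
\[
 |\ip{Y_h(q)}{Y_h(q')}|\le C_N\,\omega(h)\bigl(1+|q-q'|/h\bigr)^{-N}
\]
whenever $q,q'\in U'$ and
\begin{equation}\label{eq:chord}
 |\zeta\cdot(q'-q)|\le\tfrac14|q'-q|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:doubling},
\begin{equation}\label{eq:increment}
 \norm{X(q+hw)-X(q)}\le C(1+|w|)\,\omega(h)^{1/2}.
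\end{equation}
Hence $\norm{Y_h(q)}\le C\omega(h)^{1/2}$, which settles the case $r:=|q'-q|\le h$. Now let $\varepsilon:=h/r<1$ and $\nu:=(q'-q)/r$.

Fix a smooth function $\chi$ supported in $\{|z|\le1/100\}$ and equal to $1$ near $0$. Define the complex measure
\[
 \dd\mu(x):=\chi\Bigl(\frac{x-q}r\Bigr)h^{-d}\varphi\Bigl(\frac{x-q}h\Bigr)\dd x,
\]
and define $\mu'$ in the same way with $q'$. Both have bounded total variation. By \eqref{eq:increment} and the decay of $\varphi$, the vector $Y_h(q)$ differs from $\int(X-X(q))\dd\mu$ by $O(\varepsilon^N\omega(h)^{1/2})$, and likewise at $q'$. By \eqref{eq:polar}, it remains to bound
\begin{equation}\label{eq:four}
 \iint\bigl(K(x,q')+K(q,y)-K(x,y)-K(q,q')\bigr)\dd\mu(x)\dd\overline{\mu'}(y).
\end{equation}

Fix $y$ with $|y-q'|\le r/100$, and put $\Phi(z):=\vartheta(q+rz,y)/r$ for $|z|\le1/100$. By \eqref{eq:dist}, if $U'$ is small, each derivative of $\Phi$ is bounded independently of $q,q',y$, and
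\[
 0\le\Phi\le2,\qquad |\nabla\Phi+\nu|\le1/10.
\]
The image of $\mu$ under $x\mapsto\vartheta(x,y)/r$ is supported in $[0,2]$. Its Fourier transform at $\tau\in\R$ equals
\begin{equation}\label{eq:push}
 (2\pi\varepsilon)^{-d}\int\hat\varphi(\xi)\int e^{i(\xi\cdot z/\varepsilon-\tau\Phi(z))}\chi(z)\dd z\dd\xi.
\end{equation}
Since $|\zeta\cdot\nu|\le1/4$, on the support of the integrand we have
\[
 |\xi/\varepsilon-\tau\nabla\Phi|\ge|\zeta/\varepsilon+\tau\nu|-\tfrac1{10}(\varepsilon^{-1}+|\tau|)\ge\tfrac12(\varepsilon^{-1}+|\tau|).
\]
Integration by parts in $z$ shows that \eqref{eq:push} is $O((\varepsilon^{-1}+|\tau|)^{-N})$ for every $N$. By Fourier inversion, the image measure has total variation $O(\varepsilon^N)$ for every $N$. In particular,
\[
 |\mu(U)|\le C_N\varepsilon^N,\qquad \Bigl|\int K(x,y)\dd\mu(x)\Bigr|\le C_N\varepsilon^N\omega(2r).
\]
This includes $y=q'$, so \eqref{eq:four} is $O(\varepsilon^N\omega(2r))$. Finally, $\omega(2r)\le9\varepsilon^{-2}\omega(h)$ by \eqref{eq:doubling}, and $N$ is arbitrary.
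\end{proof}

\subsection{Counting singular points}

Step~2 below adapts the standard argument that covers the singular set of a convex function by Lipschitz hypersurfaces; compare \cite{Zajicek1979}.

\begin{proof}[Proof of Proposition~\ref{prop:size}]
Give $\Sigma_p^\gamma$ the topology induced by the map $q\mapsto A(q)$ into the space of nonempty compact subsets of $S_pM\times SM$, with the Hausdorff metric. This topology is second countable, and it is finer than the usual one. By Lindel\"of's theorem, it suffices to decompose some neighborhood $W$, in this topology, of a given $q_0\in\Sigma_p^\gamma$. Use normal coordinates at $q_0$, and identify nearby tangent spaces with $\R^d$.

\smallskip
\noindent\emph{Step 1: Choice of the wavelet.}
The function $m:=m_{q_0}(0,\cdot)$ is positively homogeneous of degree one. It is not linear, because $q_0\in\Sigma_p$, and so it is not a polynomial. The support of the distribution $\hat m$ is therefore a symmetric cone that contains a unit vector $\zeta$. Choose $\varphi$ as in Section~4.1 with $\int\varphi m\ne0$, and put
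\[
 \Lambda(q,v):=\int_{\R^d}\varphi(w)m_q(v,w)\dd w.
\]

Take $(\xi_0,\eta_0)\in A(q_0)$. As $R\to\infty$, the maximizing pairs for $m_{q_0}(R\xi_0,w)$ converge to $(\xi_0,\eta_0)$. Thus $m_{q_0}(R\xi_0,w)-R$ tends to $\eta_0\cdot w$, and its modulus is at most $|w|$. Since $\varphi$ annihilates affine functions, $\Lambda(q_0,R\xi_0)\to0$. As $\Lambda(q_0,0)\ne0$, we can fix $v\in T_pM$ with $\Lambda(q_0,v)\ne\Lambda(q_0,0)$. The numbers $\Lambda(q,v)$ and $\Lambda(q,0)$ depend continuously on $A(q)$. So for small $W$,
\begin{equation}\label{eq:Lambda}
 \Lambda(q,v)\ne\Lambda(q,0),\qquad q\in W.
\end{equation}

\smallskip
\noindent\emph{Step 2: The chords of $W$.}
Let $B$ be the set of second entries of pairs in $A(q_0)$. If $w$ is orthogonal to $B-B$, then $\partial_wm$ is constant. Hence $\hat m$ vanishes off the hyperplane $w^\perp$, and $w\cdot\zeta=0$. It follows that $\zeta$ is a linear combination of differences $\eta_1-\eta_2$ with $\eta_1,\eta_2\in B$.

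Let $q,q'\in W$, $(\xi,\eta)\in A(q)$ and $(\xi',\eta')\in A(q')$. Apply \eqref{eq:semiconcave} at $q$ and at $q'$, and add. Since $\exp_q^{-1}q'=q'-q+O(|q'-q|^2)$, we get
\[
 \ip\eta{q'-q}_q-\ip{\eta'}{q'-q}_{q'}\le C|q'-q|^2.
\]
Given $\eta_1,\eta_2\in B$, the definition of the topology lets us take $\eta$ close to $\eta_1$ and $\eta'$ close to $\eta_2$, or the other way round. So for any $\delta>0$ and sufficiently small $W$,
\[
 |(\eta_1-\eta_2)\cdot(q'-q)|\le\delta|q'-q|,\qquad q,q'\in W,\quad\eta_1,\eta_2\in B.
\]
We may therefore assume that $W\subset U'$ and that \eqref{eq:chord} holds for all $q,q'\in W$.

\smallskip
\noindent\emph{Step 3: Correlation with an increment at $p$.}
Put $p_h:=\exp_p(hv)$ and $Z_h:=X(p_h)-X(p)$. By \eqref{eq:doubling}, $\norm{Z_h}^2\le C\omega(h)$. For $q\in W$, formula \eqref{eq:polar} shows that $\ip{Y_h(q)}{Z_h}$ equals
\[
 \int_{q+hw\in U}\varphi(w)\bigl(K(p,q+hw)+K(p_h,q)-K(p_h,q+hw)-K(p,q)\bigr)\dd w.
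\]
As $\gamma$ is differentiable at $u(q)$, we have $|\gamma(t)-\gamma(u(q))|\le C_q|t-u(q)|$ for bounded $t\in I$. The bracket is thus at most $C_qh(1+|w|)$ in modulus. By \eqref{eq:variation}, dominated convergence, and $\int\varphi=0$,
\[
 \lim_{h\to0^+}h^{-1}\ip{Y_h(q)}{Z_h}=\gamma'(u(q))\bigl(\Lambda(q,v)-\Lambda(q,0)\bigr).
\]
The limit is nonzero by \eqref{eq:Lambda}. Hence $W$ is the union of the sets
\[
 E_k:=\{q\in W:|\ip{Y_h(q)}{Z_h}|\ge h/k\text{ for }0<h\le1/k\},\qquad k=1,2,\ldots.
\]

\smallskip
\noindent\emph{Step 4: Bessel's inequality.}
Let $h\le1/k$, and let $q_1,\ldots,q_n\in E_k$ be $h$-separated. Choose $c_j$ of modulus one with $c_j\ip{Y_h(q_j)}{Z_h}\ge h/k$, and put $Y:=\sum_jc_jY_h(q_j)$. Lemma~\ref{lem:orth} gives
\[
 \norm Y^2\le C\omega(h)\sum_{i,j}\bigl(1+|q_i-q_j|/h\bigr)^{-d-1}\le Cn\,\omega(h).
\]
Therefore
\[
 (nh/k)^2\le|\ip Y{Z_h}|^2\le Cn\,\omega(h)^2,
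\]
and $n\le Ck^2\omega(h)^2/h^2$.

A maximal $h$-separated set yields a cover of $E_k$ by at most this number of balls of radius $h$. Since $\omega(h)\to0$, we get $\Haus^2(E_k)=0$. If $\omega(h)=o(\sqrt h)$, we get $\Haus^1(E_k)=0$.
\end{proof}

\section{From the cut locus to the sphere}

\subsection{Metric rigidity}

\begin{lemma}\label{lem:point}
Let $\gamma\in\Gamma(M)$ with $\gamma(t)=o(\sqrt t)$ as $t\to0$. Let $v_0\in S_pM$ and $t_0:=c(v_0)<\infty$. Suppose that $\gamma$ has a nonzero derivative at every cut distance in a neighborhood of $t_0$. Then $\Cut(p)$ is a single point and $t_0=D$.
\end{lemma}

\begin{proof}
Put $p^*:=e(v_0)$. By Proposition~\ref{prop:size}, $p^*$ has an open neighborhood $V$ with $\Haus^1(\Sigma_p\cap V)=0$. The set
\[
 O:=\{v\in S_pM:c(v)=t_0,\ e(v)=p^*\}
\]
is closed and nonempty. If $v\in O$ and $\Delta\subset S_pM$ is a small closed disc about $v$, then $e(\Delta)$ is a compact connected subset of $\Cut(p)\cap V$. By Lemma~\ref{lem:cut}(i) it equals $\{p^*\}$, and then $c=u\circ e=t_0$ on $\Delta$. So $O$ is also open. Since $d\ge2$, we conclude that $O=S_pM$ and $\Cut(p)=\{p^*\}$.

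Every point of $M$ now lies on a segment from $p$ to $p^*$. For all $x,y\in M$,
\[
 2\vartheta(x,y)\le\vartheta(x,p)+\vartheta(p,y)+\vartheta(x,p^*)+\vartheta(p^*,y)=2t_0.
\]
Hence $D=t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Since $\alpha+(d-1)/2>1$, Theorem~\ref{thm:smooth}(ii) gives $\gamma\in C^1(0,D)$. Every $t_0\in(\iota,D)$ is a cut distance. If $\gamma'(t_0)\ne0$, Lemma~\ref{lem:point} would give $t_0=D$. Thus $\gamma'=0$ on $(\iota,D)$, which proves (i).

Suppose that $\gamma$ has a nonzero derivative at a cut distance $t_0$. If $\iota<D$, then by (i) $\gamma$ is constant on a nondegenerate interval containing $t_0$, which is impossible. So $\iota=D<\infty$, the manifold is closed, and $D$ is the only cut distance. Lemma~\ref{lem:point} now applies at every point, and Theorem~\ref{thm:wieder} proves (ii).

For the last assertion take $\gamma(t)=t$. The converse is L\'evy's theorem \cite{Levy1959}.
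\end{proof}

\subsection{Topological rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Fix $p\in M$. The hypothesis gives $\Sigma_p^\gamma=\Sigma_p$. By Proposition~\ref{prop:size} and Lemma~\ref{lem:cut}(ii), every compact subset of $\Cut(p)$ has covering dimension at most one.

Suppose that the differential of $\exp_p$ at $c(v)v$ has rank at least three. It does not annihilate $v$, so it is injective on some three-dimensional subspace $L\ni v$ of $T_pM$. Then $\exp_p|_L$ is injective near $c(v)v$. Hence $e$ embeds a small closed two-dimensional disc of $L\cap S_pM$ into $\Cut(p)$. This contradiction proves (i).

Let $M$ be closed and put $M':=M\setminus\{p\}$. Cover $\Cut(p)$ by finitely many small relatively open sets, no three of which meet. The nerve of the cover is a graph $\mathcal G$, and a partition of unity gives a map $\Cut(p)\to\mathcal G$. Send each vertex of $\mathcal G$ to a point of its set and each edge to a short geodesic. The composite $\Cut(p)\to\mathcal G\to M'$ is uniformly close to the inclusion, and hence homotopic to it. Since $\Cut(p)$ is a deformation retract of $M'$, the identity of $M'$ factors up to homotopy through $\mathcal G$.

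It follows that $\pi_1(M')$ is a subgroup of a free group, hence free, and that $H_j(M')=0$ for $j\ge2$ with any coefficients. As $d\ge3$, we have $\pi_1(M)=\pi_1(M')$. The map $H_j(M')\to H_j(M)$ is onto for $j\le d-1$, so $H_j(M)=0$ for $2\le j\le d-1$. By Poincar\'e duality,
\[
 \operatorname{Hom}(\pi_1(M),\mathbb Z/2)=H^1(M;\mathbb Z/2)\cong H_{d-1}(M;\mathbb Z/2)=0.
\]
The free group $\pi_1(M)$ is therefore trivial. Thus $M$ is a simply connected homology sphere, and so a homotopy sphere. By the theorems of Smale \cite{Smale1961}, Freedman \cite{Freedman1982} and Perelman (see \cite{MT2007}), it is homeomorphic to $\Sph^d$.
\end{proof}

\section{The two-dimensional example}

\begin{proof}[Proof of Theorem~\ref{thm:rp2}]
By scaling, we may take $\RP^2$ to be the quotient of the unit sphere. It suffices to show that
\begin{equation}\label{eq:example}
 \psi(\theta):=1-\sqrt{\tfrac2\pi\min\{\theta,\pi-\theta\}}
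\end{equation}
is positive definite on $\Sph^2$, that is, has nonnegative Legendre coefficients \cite{Schoenberg1942}. The coefficient of degree zero is positive, and those of odd degree vanish. Let $n=2m\ge2$, and put
\[
 N:=n(n+1),\qquad y(\theta):=P_n(\cos\theta),\qquad a:=|P_n(0)|=\frac{(1/2)_m}{m!}.
\]
We must show that $I_n:=\int_0^{\pi/2}\sqrt\theta\,y\sin\theta\dd\theta$ is nonpositive.

We have $(y'\sin\theta)'=-Ny\sin\theta$ and $y'(\pi/2)=0$. Two integrations by parts give
\begin{align}
 -2NI_n&=\int_0^{\pi/2}(\theta^{-1/2}\sin\theta)'\,y\dd\theta-\sqrt{2/\pi}\,P_n(0)\notag\\
 &=\frac12\int_0^{\pi/2}\frac{y\dd\theta}{\sqrt{\sin\theta}}-\int_0^{\pi/2}w\,y\sin\theta\dd\theta-\sqrt{2/\pi}\,P_n(0),\label{eq:three}
\end{align}
where
\[
 w(\theta):=\theta^{-3/2}\Bigl(\frac12\Bigl(\frac\theta{\sin\theta}\Bigr)^{3/2}+\frac12-\theta\cot\theta\Bigr).
\]

For the first integral, put $B:=\int_0^{\pi/2}(\sin\theta)^{-1/2}\dd\theta\ge\sqrt{2\pi}$. We have
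\[
 y={}_2F_1(-m,m+\tfrac12;1;\sin^2\theta),\qquad
 \int_0^{\pi/2}(\sin\theta)^{2j-1/2}\dd\theta=B\,\frac{(1/4)_j}{(3/4)_j}.
\]
The Pfaff--Saalsch\"utz formula therefore gives
\[
 \int_0^{\pi/2}\frac{y\dd\theta}{\sqrt{\sin\theta}}=B\;{}_3F_2\bigl(-m,m+\tfrac12,\tfrac14;1,\tfrac34;1\bigr)=Ba.
\]

For the second integral, recall that $\log(\theta/\sin\theta)$ and $1-\theta\cot\theta$ are power series in $\theta^2$ with nonnegative coefficients and no constant term. Hence $w$ is nonnegative and increasing, with $w(\pi/2)=\frac12+\frac12(2/\pi)^{3/2}<1$. By the second mean value theorem, for some $\theta_*\in[0,\pi/2]$,
\[
 \Bigl|\int_0^{\pi/2}w\,y\sin\theta\dd\theta\Bigr|\le\Bigl|\int_{\theta_*}^{\pi/2}y\sin\theta\dd\theta\Bigr|=\frac{|y'(\theta_*)|\sin\theta_*}N.
\]
The function $(y'^2+Ny^2)\sin^2\theta$ has derivative $Ny^2\sin2\theta\ge0$ on $[0,\pi/2]$, so it is at most $Na^2$. The second integral is thus at most $a/\sqrt N\le a/\sqrt6$ in modulus.

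Inserting these estimates in \eqref{eq:three}, we obtain
\[
 -2NI_n\ge a\bigl(\sqrt{\pi/2}-1/\sqrt6-\sqrt{2/\pi}\bigr)>a\,(1.25-0.41-0.80)>0.\qedhere
\]
\end{proof}

The function \eqref{eq:example} has a corner at the equator. It is a closed-form instance of the failure of differentiability on $\Sph^2$ that Ge \cite{Ge2026} obtained from a series.

\section{The fractional index}

Following Istas \cite{Istas2005}, consider the \emph{fractional index}
\[
 \alpha_*(M):=\sup\{\alpha>0:t^\alpha\in\Gamma(M)\},\qquad\sup\emptyset:=0.
\]

\begin{corollary}\label{cor:index}
For a closed manifold $M$, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is a round sphere;
\item $(M,\vartheta)$ embeds isometrically in an $L^1$ space;
\item $M$ carries L\'evy's Brownian field;
\item $\exp(-\vartheta/\ell)$ is positive definite for at least one $\ell>0$;
\item $\alpha_*(M)>1/2$.
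\end{enumerate}
Moreover, the index of a closed manifold is as follows.
\begin{center}
\begin{tabular}{@{}lc@{}}
\toprule
Manifold & $\alpha_*(M)$\\
\midrule
round sphere & $1$\\
round $\RP^2$ & $1/2$\\
not a round sphere & $\le1/2$\\
$d\ge3$, not homeomorphic to $\Sph^d$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
\end{corollary}

\begin{proof}
Indicators of hemispheres give (i)$\Rightarrow$(ii). Since $L^1$ is of negative type, (ii)$\Rightarrow$(iii). Clearly (iii) implies (v), and it implies (iv) by \cite{Schoenberg1938b}. Each of (iv) and (v) implies (i), by Theorem~\ref{thm:rigid}(ii) applied to $1-e^{-t/\ell}$ or to $t^\alpha$. The first row of the table is in \cite{Levy1959,Istas2005}. The other rows follow from Theorems~\ref{thm:rigid}--\ref{thm:rp2}.
\end{proof}

The powered exponential, generalized Cauchy and Mat\'ern correlation functions all have negative derivative on $(0,\infty)$. By Theorem~\ref{thm:top}, none of them is positive definite, for any choice of parameters, on a closed manifold of dimension at least three that is not a topological sphere. For surfaces, the existence problem for L\'evy's field is solved without assuming compactness.

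\begin{corollary}
A complete surface is of negative type if and only if it is a round sphere or is simply connected and has no conjugate points.
\end{corollary}

\begin{proof}
The second alternative is equivalent to $\iota=\infty$, so necessity follows from Theorem~\ref{thm:rigid}(ii). Sufficiency is the classical Crofton argument; compare \cite{MC1968}. If $\iota=\infty$, then $M$ is diffeomorphic to a plane, each oriented geodesic $\ell$ bounds a left half-plane $H_\ell$, and distinct geodesics meet at most once. The oriented geodesics crossing a segment have Liouville measure four times its length. Hence $4\vartheta(x,y)=\int|\mathbf 1_{H_\ell}(x)-\mathbf 1_{H_\ell}(y)|^2\dd\ell$, and $\vartheta$ is of negative type.
\end{proof}

Two questions are not decided here. We do not know whether a nonround metric on a topological sphere of dimension $d\ge3$ can have index in $(0,1/2]$; it would have to satisfy Theorem~\ref{thm:top}(i). Nor does our method determine which manifolds of dimension $d\ge3$ without cut points are of negative type.

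\begin{thebibliography}{99}

\bibitem{Besse1978}
A.~L. Besse, \emph{Manifolds all of whose Geodesics are Closed}, Springer, 1978.

\bibitem{BMN2024}
D.~Bilyk, R.~W. Matzke, and J.~Nathe, \emph{Geodesic distance Riesz energy on projective spaces}, preprint, 2024.

\bibitem{CCF2017}
P.~Cannarsa, W.~Cheng, and A.~Fathi, \emph{On the topology of the set of singularities of a solution to the Hamilton--Jacobi equation}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 176--180.

\bibitem{FH1974}
J.~Faraut and K.~Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier \textbf{24} (1974), 171--217.

\bibitem{FH2016}
A.~Feragen and S.~Hauberg, \emph{Open problem: kernel methods on manifolds and metric spaces. What is the probability of a positive definite geodesic exponential kernel?}, Proc. 29th Conference on Learning Theory, 2016.

\bibitem{Freedman1982}
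M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{Ge2026}
Y.~Ge, \emph{Optimal differentiability of isotropic positive definite functions on even-dimensional spheres}, arXiv:2608.26092.

\bibitem{Gneiting1999}
T.~Gneiting, \emph{On the derivatives of radial positive definite functions}, J. Math. Anal. Appl. \textbf{236} (1999), 86--93.

\bibitem{Gneiting2013}
T.~Gneiting, \emph{Strictly and non-strictly positive definite functions on spheres}, Bernoulli \textbf{19} (2013), 1327--1349.

\bibitem{Green1963}
L.~W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. \textbf{78} (1963), 289--299.

\bibitem{HKM2002}
P.~G. Hjorth, S.~L. Kokkendorff, and S.~Markvorsen, \emph{Hyperbolic spaces are of strictly negative type}, Proc. Amer. Math. Soc. \textbf{130} (2002), 175--181.

\bibitem{Hormander1990}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

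\bibitem{HW1941}
W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{Istas2005}
J.~Istas, \emph{Spherical and hyperbolic fractional Brownian motion}, Electron. Commun. Probab. \textbf{10} (2005), 254--262.

\bibitem{Levy1959}
P.~L\'evy, \emph{Le mouvement brownien fonction d'un point de la sph\`ere de Riemann}, Rend. Circ. Mat. Palermo \textbf{8} (1959), 297--310.

\bibitem{MT2007}
J.~Morgan and G.~Tian, \emph{Ricci Flow and the Poincar\'e Conjecture}, Amer. Math. Soc., 2007.

\bibitem{MC1968}
E.~A. Morozova and N.~N. Chentsov, \emph{P.~L\'evy's random fields}, Theory Probab. Appl. \textbf{13} (1968), 153--156.

\bibitem{Sakai1996}
T.~Sakai, \emph{Riemannian Geometry}, Amer. Math. Soc., 1996.

\bibitem{Sakamoto1982}
K.~Sakamoto, \emph{Helical immersions into a unit sphere}, Math. Ann. \textbf{261} (1982), 63--80.

\bibitem{Schoenberg1938}
I.~J. Schoenberg, \emph{Metric spaces and completely monotone functions}, Ann. of Math. \textbf{39} (1938), 811--841.

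\bibitem{Schoenberg1938b}
I.~J. Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\bibitem{Schoenberg1942}
I.~J. Schoenberg, \emph{Positive definite functions on spheres}, Duke Math. J. \textbf{9} (1942), 96--108.

\bibitem{Smale1961}
S.~Smale, \emph{Generalized Poincar\'e's conjecture in dimensions greater than four}, Ann. of Math. \textbf{74} (1961), 391--406.

\bibitem{TZ2017}
M.~Tr\"ubner and J.~F. Ziegel, \emph{Derivatives of isotropic positive definite functions on spheres}, Proc. Amer. Math. Soc. \textbf{145} (2017), 3017--3031.

\bibitem{Venet2016}
N.~Venet, \emph{On the existence of fractional Brownian fields indexed by manifolds with closed geodesics}, preprint, 2016.

\bibitem{Venet2019}
N.~Venet, \emph{Nonexistence of fractional Brownian fields indexed by cylinders}, Electron. J. Probab. \textbf{24} (2019).

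\bibitem{Yang1980}
C.~T. Yang, \emph{Odd-dimensional wiedersehen manifolds are spheres}, J. Differential Geom. \textbf{15} (1980), 91--96.

\bibitem{Zajicek1979}
L.~Zaj\'i\v{c}ek, \emph{On the differentiation of convex functions in finite and infinite dimensional spaces}, Czechoslovak Math. J. \textbf{29} (1979), 340--348.

\bibitem{Ziegel2014}
J.~F. Ziegel, \emph{Convolution roots and differentiability of isotropic positive definite functions on spheres}, Proc. Amer. Math. Soc. \textbf{142} (2014), 2063--2077.

\end{thebibliography}
\end{document}
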